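\documentclass[11pt, reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{geometry}
\usepackage[linktocpage=true]{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\fo}{{\mathfrak o}}
\newcommand{\Bst}{{\mathbf B}_{\rm st}}
\newcommand{\BdR}{{\mathbf B}_{\rm dR}}
\newcommand{\Blog}{{\mathbf B}_{\log}}
\newcommand{\rg}{{\rm R}\Gamma}
\newcommand{\et}{\text{\rm \'et}}
\newcommand{\proet}{\text{\rm pro\'et}}
\newcommand{\HK}{{\rm HK}}
\newcommand{\dR}{{\rm dR}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nrd}{Nrd}
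\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\length}{length}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title[The Shimura curve of a definite quaternion algebra]{Hyodo-Kato cohomology and real multiplication: the Shimura curve of a definite quaternion algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a moduli interpretation of the quotient of Drinfeld's upper half plane by the Ihara group $\SL_2(\Z[1/p])$. Up to a double cover, it classifies abeloid surfaces with an action of a definite quaternion order. Almost all of these surfaces are non-algebraic, and the real quadratic points are exactly those with real multiplication. At the primes $q\neq p$, the same moduli problem produces the intersection numbers in the Darmon-Vonk factorization conjecture. Although the Ihara group is dense in $\SL_2(\Q_p)$, we show that the quotient and all smooth proper families over it have finite dimensional $p$-adic \'etale cohomology and satisfy the semistable conjecture. We compute the Hyodo-Kato cohomology of the Kuga-Sato families in terms of newforms.
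\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The semistable conjecture holds for proper smooth rigid analytic varieties \cite{CN2}, and Shao \cite{Sha} has extended it to almost proper ones. He also shows that on algebraic varieties the analytic Hyodo-Kato cohomology is the algebraic one. So what the analytic theory adds concerns non-algebraic spaces, and one would like to know whether these spaces have arithmetic content. In this article we show that they do. The theory of real quadratic points on the $p$-adic upper half plane takes place on a moduli space of non-algebraic rigid varieties, and this moduli space satisfies the semistable conjecture.

Let $B$ be a \emph{definite} quaternion algebra over $\Q$ of discriminant $\Delta$, and let $O\subset B$ be a maximal order. For a prime $q$, let $B(q)$ be the quaternion algebra whose invariants differ from those of $B$ exactly at $q$ and $\infty$. It is indefinite. Let $R(q)\subset B(q)$ be a maximal $\Z[1/q]$-order, which is unique up to conjugation, and put
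$$\Gamma^{\pm}(q)=\{\gamma\in R(q):\Nrd\gamma=\pm1\},\qquad \Gamma(q)=\{\gamma\in R(q):\Nrd\gamma=1\}.$$

We fix a prime $p\mid\Delta$. Let $K$ be the completed maximal unramified extension of $\Q_p$, let $C$ be the completion of $\overline K$, and let $\mathscr G_K={\rm Gal}(\overline K/K)$. We write $\Omega=\mathbb P^1_K\setminus\mathbb P^1(\Q_p)$ for Drinfeld's upper half plane. The algebra $B(p)$ is split at $p$, so $\Gamma^\pm(p)$ acts on $\Omega$. The main example is $\Delta=p$. Then $B(p)=M_2(\Q)$, and $\Gamma(p)=\SL_2(\Z[1/p])$ is the Ihara group.

\subsection{A moduli space for real quadratic points}

The theorem of \v{C}erednik and Drinfeld \cite{Cer,Dri} identifies the Shimura curve of an indefinite quaternion algebra with a quotient of $\Omega$ by a discrete group, which comes from a definite algebra. Darmon \cite{Dar} discovered that the dense subgroup $\SL_2(\Z[1/p])$ of $\SL_2(\Q_p)$ behaves in many ways like such a discrete group, with real quadratic points of $\Omega$ in the role of CM points. This analogy has led to Stark-Heegner points \cite{Dar,Gre}, Darmon cycles \cite{RS} and real quadratic singular moduli \cite{DV1,DV2,DV3}. These are all defined through group cohomology. To our knowledge, no moduli interpretation of the quotient or of its real quadratic points has been given.

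We obtain one by exchanging the two quaternion algebras. Let $\cM$ be the stack of abelian schemes of relative dimension $2$ with an action of $O$ satisfying Drinfeld's special condition. No polarization is imposed, and in general none exists. Let $\cM_q$ be the supersingular part of $\cM$ over $\Spf W(\overline\F_q)$ (Definition \ref{def:M}). For $q\mid\Delta$ every point in characteristic $q$ is supersingular.

\begin{theorem}[Theorem \ref{thm:unif}]\label{intro:unif}
For every prime $q$ there is an isomorphism of stacks
$$\cM_q\simeq[X_q/\Gamma^\pm(q)].$$
Here $X_q$ is the semistable formal model of the $q$-adic upper half plane if $q\mid\Delta$, and the Lubin-Tate space of height $2$ if $q\nmid\Delta$.
\end{theorem}

Recall that an \emph{abeloid variety} is a connected smooth proper rigid analytic group.

\begin{theorem}[Theorem \ref{thm:RM}]\label{intro:RM}
The groupoid of abeloid surfaces over $C$ with an action of $O$ is $[\Omega(C)/\Gamma^\pm(p)]$. If $A_\tau$ is the surface attached to $\tau\in\Omega(C)$, then
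$$\End_O(A_\tau)\otimes\Q=\{b\in B(p): b\text{ preserves the line }\tau\subset C^2\}.$$
This algebra is $\Q$ or a quadratic field. The surface $A_\tau$ is algebraic if and only if it is an imaginary quadratic field.
\end{theorem}

For $\Delta=p$, a real quadratic irrationality $\tau\in\Omega(C)$ therefore corresponds to a non-algebraic abeloid surface with real multiplication by $\Q(\tau)$. The stabilizer of $\tau$, along which Darmon integrates, is a group of automorphisms of this surface.

The stack $\cM$ is defined over $\Z$, so real multiplication cycles can also be intersected at the other primes.

\begin{theorem}[Theorem \ref{thm:int}]\label{intro:int}
Let $q\nmid\Delta$. The intersection number on $[X_q/\Gamma(q)]$ of two real multiplication cycles of coprime discriminants is the $q$-weighted intersection number of Darmon and Vonk.
\end{theorem}

Darmon and Vonk \cite{DV1,DV2} conjecture that these numbers, which are defined with geodesics on the Shimura curve of discriminant $pq$, give the valuations above $q$ of singular moduli defined on the $p$-adic upper half plane. By Theorems \ref{intro:unif} and \ref{intro:int}, the two sides of their conjecture come from a single moduli problem, completed at $p$ and at $q$. This is also the situation in the theorem of Gross and Zagier \cite{GZ}.

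\subsection{Semistable conjecture for quotients by dense subgroups}

Let $\Gamma$ be a discrete group with a homomorphism to $\SL_2(\Q_p)$. We say that $\Gamma$ is \emph{of finite type} if some normal subgroup of finite index has finitely many orbits on the Bruhat-Tits tree, with vertex and edge stabilizers that have finite classifying complexes. The group $\Gamma(p)$ is of finite type. If $\Gamma$ acts on a rigid variety $Y$, the cohomology of the stack $[Y/\Gamma]$ is by definition the $\Gamma$-equivariant cohomology of $Y$.

\begin{theorem}[Theorem \ref{thm:cst}]\label{intro:cst}
Let $\Gamma$ be of finite type, and let $Y\to\Omega$ be smooth, proper and $\Gamma$-equivariant. Then the \'etale, Hyodo-Kato and Hodge cohomology groups of $[Y/\Gamma]$ are finite dimensional, and the Hodge-de Rham spectral sequence degenerates at $E_1$. There is a natural isomorphism
$$H^i_{\et}([Y/\Gamma]_C,\Q_p)\otimes_{\Q_p}\Bst\simeq H^i_{\HK}([Y/\Gamma]_C)\otimes_K\Bst,$$
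compatible with $\varphi$, $N$, $\mathscr G_K$ and, over $\BdR$, with the filtrations.
\end{theorem}

The quotient is essential here. The \'etale cohomology of $\Omega$ is infinite dimensional, and the pro-\'etale semistable conjecture can fail for smooth proper families over Stein curves \cite{CNS}.

Theorem \ref{intro:unif} supplies such families, namely the fiber powers of the universal abeloid surface. For even $k\geq2$, the $k$-th power gives a $\Q_p$-local system $\mathbb L_k$ of rank $k+1$ on $[\Omega/\Gamma(p)]$.

\begin{theorem}[Theorem \ref{thm:KS}]\label{intro:KS}
Let $s$ be the dimension of the space of newforms of weight $k+2$ on $\Gamma_0(\Delta)$. The groups $H^i_{\et}([\Omega/\Gamma(p)]_C,\mathbb L_k)$ vanish for $i\neq2$. For $i=2$ one gets a semistable representation of $\mathscr G_K$ of dimension $4s$. Its Hodge filtration jumps at $0$ and $k+1$, its Frobenius slopes are $k/2$ and $k/2+1$, and these four multiplicities are $2s$. Its monodromy operator has rank $2s$.
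\end{theorem}

\begin{rem}
(1) These are the invariants of $\bigoplus_fV_f^{\oplus2}$, where $V_f$ is the Galois representation of a newform $f$. We expect the two representations of $\mathscr G_K$ to be isomorphic, and our filtered $(\varphi,N)$-module to be the monodromy module of Rotger and Seveso \cite{RS}. We do not prove either statement.

(2) We do not prove the algebraicity conjectures of \cite{Dar,DV1}. The stack $\cM$ is not an algebraic curve over $\Q$, and its cohomology only carries a local Galois action.
\end{rem}

\subsection{The proofs}

The arguments are organized as follows.

\begin{itemize}
\item \emph{Uniformization.} We follow Drinfeld \cite{Dri} and Rapoport-Zink \cite[Chapter 6]{RZ}. They start from a moduli problem that is known to be algebraic, and ours is not. The substitute is Proposition \ref{prop:local}: \'etale locally, every supersingular family is $q$-power isogenous to a constant one. Theorem \ref{intro:RM} then follows from L\"utkebohmert's structure theorem for abeloid varieties, and Theorem \ref{intro:int} from Gross's theorem on canonical liftings.
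\item \emph{Finiteness.} The cohomology of $[Y/\Gamma]$ is built in finitely many steps from that of quasi-compact open subsets of $Y$. These subsets can be shrunk without changing the result. So Scholze's version \cite{Sch} of the Cartan-Serre argument applies, and it gives a primitive comparison theorem.
\item \emph{The period isomorphism.} Bosco's comparison theorem \cite{Bos2} on the quasi-compact pieces gives a period map. The primitive comparison theorem shows that its determinant is nonzero, and Galois equivariance shows that the determinant is a unit.
\item \emph{Kuga-Sato families.} We use an equivariant weight spectral sequence. For discrete groups, the corresponding computation is due to Iovita and Spie\ss\ \cite{IS}. The cohomology of $\Omega$ itself with these coefficients is studied in \cite{Van}.
\end{itemize}

\subsection{Structure of the article}

Section 2 collects the results that we quote. Section 3 defines the moduli stack and proves the uniformization theorem. Section 4 treats real multiplication, intersection numbers and the primitive comparison theorem. Section 5 deduces the semistable conjecture and computes the cohomology of the Kuga-Sato families.

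\subsection*{Notation and conventions}

We write $B_\ell=B\otimes\Q_\ell$ and $O_\ell=O\otimes\Z_\ell$. A \emph{$q$-quasi-isogeny} of abelian schemes is an isomorphism in the category whose morphisms are, locally on the base, $\Hom\otimes\Z[1/q]$. Complexes are objects of derived $\infty$-categories, $[M\to M']$ is the mapping fiber, and $M^{h\Gamma}$ denotes homotopy fixed points. Cohomology complexes of rigid varieties are solid modules as in \cite{Bos2}, and their tensor products are solid. In particular Hyodo-Kato cohomology has coefficients in the complete field $K$.

\section{Preliminaries}

\subsection{Abelian schemes and abeloid varieties}\label{sec:ab}

We use the following standard facts. None of them needs a polarization.

\begin{enumerate}
\item[(A1)] Abelian schemes satisfy \'etale descent \cite[Theorem I.1.9]{FC}. For abelian schemes $A,A'$ over $S$, the functor $\underline{\Hom}(A,A')$ is a separated $S$-scheme which is unramified and locally of finite presentation. This follows from Artin's representability theorem \cite{Art} and the rigidity lemma.
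\item[(A2)] Suppose that $q$ is nilpotent on $S$ and that $S_0\subset S$ is defined by a nilpotent ideal. Lifting an abelian scheme or a homomorphism from $S_0$ to $S$ is equivalent to lifting it on $q$-divisible groups. Every homomorphism lifts after multiplication by a power of $q$ \cite[\S1]{Kat2}.
\item[(A3)] A supersingular abelian surface $A$ over an algebraically closed field of characteristic $q$ is isogenous to $E^2$, where $E$ is any supersingular elliptic curve over $\overline\F_q$ \cite[Theorem 4.2]{Oor}. Hence $\End(A)\otimes\Z_\ell=\End(A[\ell^\infty])$ for all primes $\ell$. In a family, the supersingular locus is closed \cite[\S2.3]{Kat1}.
\item[(A4)] An abeloid variety $A$ over $C$ is a quotient $G/M$, where $G$ is an extension of the generic fiber of a formal abelian scheme by a torus $T$, and $M$ is a lattice of rank $\dim T\leq\dim A$. The lattice and the formal abelian scheme are functorial in $A$ (\cite[Chapter 7]{Lut}, \cite{BL}).
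\end{enumerate}

\subsection{Drinfeld and Lubin-Tate spaces}\label{sec:RZ}

Let $q$ be a prime and $W=W(\overline\F_q)$. If $q\mid\Delta$, an action of $O_q$ on a $q$-divisible group of dimension $2$ is \emph{special} if, at each geometric point of characteristic $q$, the subring $\Z_{q^2}\subset O_q$ acts on the Lie algebra through both of its characters. If $q\nmid\Delta$, we call every action special.

For $q\mid\Delta$, let $\mathbb X$ be a special formal $O_q$-module of height $4$ over $\overline\F_q$. For $q\nmid\Delta$, let $\mathbb X=E[q^\infty]^2$ with the action of $O_q=M_2(\Z_q)$. In both cases $\mathbb X$ is isoclinic of slope $1/2$, and $\End_{O_q}(\mathbb X)\otimes\Q\simeq B(q)_q$.

For a $W$-scheme $S$ on which $q$ is locally nilpotent, put $\overline S=S\otimes\F_q$. Let $\cN(S)$ be the set of isomorphism classes of pairs $(X,\rho)$, where $X$ is a $q$-divisible group over $S$ with a special action of $O_q$, and $\rho:\mathbb X_{\overline S}\to X_{\overline S}$ is an $O_q$-linear quasi-isogeny. The group $J=B(q)_q^\times$ acts on $\cN$ through $\rho$.

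\begin{theorem}[\cite{Dri,BC,LT}]\label{thm:Dr}
The height of $\rho$ is even, and $g\in J$ has height $2v_q(\Nrd g)$. Let $X_q\subset\cN$ be the locus of height $0$.

(i) If $q\mid\Delta$, then $X_q$ is the standard semistable formal model over $W$ of the $q$-adic upper half plane. The elements of $J=\GL_2(\Q_q)$ with unit determinant act by homographies.

(ii) If $q\nmid\Delta$, then $X_q\simeq\Spf W[[u]]$ is the deformation space of $E[q^\infty]$.
\end{theorem}

\begin{theorem}[{\cite[\S\S2--3]{Gro}}]\label{thm:Gross}
Suppose that $q\nmid\Delta$. Let $O'_q=\End(E[q^\infty])$, and let $\fo_q\subset O'_q$ be a subring isomorphic to $\Z_{q^2}$. The closed formal subscheme of $X_q$ over which $\fo_q$ lifts is $\Spf W$. For $n\geq1$, the elements of $O'_q$ that lift to $\Spec W/q^n\subset\Spf W$ are those of $\fo_q+q^{n-1}O'_q$.
\end{theorem}

\subsection{Comparison theorems}

Almost finitely generated $\cO_C$-modules are stable under submodules, quotients and extensions \cite[\S2]{Sch}.

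\begin{theorem}\label{thm:Sch}
(i) \cite[Lemma 5.6]{Sch} Let $U$ be a rational subset of the torus $\{|T|=1\}$ over $C$, let $U'\Subset U$ be a relatively compact rational subset, and let $\mathbb L$ be an $\F_p$-local system on $U$. Then
$$H^i(U,\mathbb L\otimes\cO^+/p)\to H^i(U',\mathbb L\otimes\cO^+/p)$$
has almost finitely generated image.

(ii) \cite[Corollary 5.11]{Sch}, \cite[Theorem 10.5.1]{SW} If $f$ is a smooth proper morphism of rigid varieties over $C$, then $R^jf_*\F_p$ is a local system, and $R^jf_*\F_p\otimes\cO^+/p\to R^jf_*(\cO^+/p)$ is an almost isomorphism.
\end{theorem}

Let $\Blog$ be the logarithmic period ring of Fargues and Fontaine. The Hyodo-Kato cohomology below is that of \cite{CN1}, in the solid form of \cite{Bos2}.

\begin{theorem}[\cite{Bos1}, {\cite[Theorems 1.4 and 1.6]{Bos2}}]\label{thm:Bos}
Let $Z$ be a smooth, quasi-compact and separated rigid variety over $K$. The following hold functorially in $Z$.

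(i) $\rg_{\HK}(Z_C)\otimes_KC\simeq\rg_{\dR}(Z)\otimes_KC$.

(ii) There is a filtered isomorphism $\rg_{\proet}(Z_C,\mathbb B_{\dR})\simeq\rg_{\dR}(Z)\otimes_K\BdR$.

(iii) The map induced by $\Q_p\to\mathbb B_{\dR}$ factors $\mathscr G_K$-equivariantly as
$$\rg_{\proet}(Z_C,\Q_p)\to(\rg_{\HK}(Z_C)\otimes_K\Blog[1/t])^{N=0,\varphi=1}\to\rg_{\dR}(Z)\otimes_K\BdR,$$
where the second arrow comes from a $\Blog[1/t]$-linear map, the Hyodo-Kato morphism.
\end{theorem}

We also need two facts on period rings. For a finite dimensional $(\varphi,N)$-module $D$ over $K$ one has \cite[Chapter 10]{FF}
\begin{equation}\label{eq:Blog}
(D\otimes_K\Blog[1/t])^{N=0,\varphi=1}=(D\otimes_K\Bst)^{N=0,\varphi=1}.
\end{equation}
Every $\mathscr G_K$-stable $K$-line in $\Bst$ is of the form $Kt^n$ \cite[\S5.1]{Fon}.

\section{The moduli stack and its uniformization}

In this section $q$ is any prime, and $W=W(\overline\F_q)$.

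\begin{defn}\label{def:M}
For a scheme $S$, let $\cM(S)$ be the groupoid of abelian schemes $A/S$ of relative dimension $2$ with a ring homomorphism $O\to\End(A)$ that is special at the primes dividing $\Delta$. Let $\cM_q$ be the stack, on $W$-schemes where $q$ is locally nilpotent, of those $A$ whose geometric fibers are supersingular.
\end{defn}

By (A1) these are stacks for the \'etale topology.

\subsection{Geometric points}

Let $R$ be a maximal $\Z[1/q]$-order in $B(q)$, and put $\widehat R=\prod_{\ell\neq q}R_\ell$. Since $B(q)$ is indefinite, $\Nrd B(q)^\times=\Q^\times$, and the norm one group $B(q)^1$ is dense in its finite ad\`elic points \cite[III.4]{Vig}. Moreover $\Nrd R_\ell^\times=\Z_\ell^\times$. Adjusting first the norm and then using density, we get
\begin{equation}\label{eq:sa}
(B(q)\otimes\mathbb A_f^q)^\times=B(q)^\times\cdot\widehat R^\times .
\end{equation}
Similarly, $R^\times$ contains an element of reduced norm $q$. Indeed, choose $b\in B(q)^\times$ and $u\in\widehat R^\times$ of norm $q$, and write $bu^{-1}=b_1u_1$ with $b_1\in B(q)^1$ and $u_1\in\widehat R^\times$. Then $b_1^{-1}b$ is such an element.

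\begin{lem}\label{lem:points}
(i) There is $A_0\in\cM_q(\overline\F_q)$ with $A_0[q^\infty]\simeq\mathbb X$. The ring $R=\End_O(A_0)[1/q]$ is a maximal $\Z[1/q]$-order in $B(q)$.

(ii) Let $A$ be an abelian surface with an action of $O$ over an algebraically closed field $\kappa\supset\overline\F_q$. If $q\mid\Delta$, then $A$ is supersingular. If $A$ is supersingular, there is an $O$-linear $q$-quasi-isogeny $A_{0,\kappa}\to A$.
\end{lem}

\begin{proof}
For any $A$ as in (ii) and $\ell\neq q$, the $B_\ell$-module $V_\ell A$ has dimension $4$, so it is free of rank one. Since $O_\ell$ is maximal, $T_\ell A$ is free of rank one over $O_\ell$.

(i) The algebra $\End(E^2)\otimes\Q$ is central simple of degree $4$ and ramified exactly at $q$ and $\infty$. So it is isomorphic to $B\otimes B(q)$. By Skolem-Noether there is a $B_q$-linear quasi-isogeny between $E^2[q^\infty]$ and $\mathbb X$. Choose $A_0$ isogenous to $E^2$ with $q$-divisible group $\mathbb X$ and with $O$-stable Tate modules at all $\ell\neq q$. Then $O$ acts on $A_0$, and $R\otimes\Q=B(q)$. By (A3), $R_\ell=\End_{O_\ell}(T_\ell A_0)\simeq O_\ell^{\rm op}$, which is maximal.

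(ii) If $q\mid\Delta$, the rational Tate module of the \'etale part of $A[q^\infty]$ is a module over the division algebra $B_q$, of dimension at most $2$ over $\Q_q$. So it is zero. An abelian surface of $q$-rank zero is supersingular.

Now let $A$ be supersingular. By (A3) and Skolem-Noether there is a $B$-linear quasi-isogeny $f:A_{0,\kappa}\to A$. The prime-to-$q$ Tate modules $f^{-1}(T^qA)$ and $T^qA_0$ are both free of rank one. Hence $f^{-1}(T^qA)=g\,T^qA_0$ for some $g\in(B(q)\otimes\mathbb A_f^q)^\times$. Write $g=bu$ as in \eqref{eq:sa}. Then $f\circ b$ maps $T^qA_0$ onto $T^qA$, so it is a $q$-quasi-isogeny.
\end{proof}

From now on we fix $A_0$ and take $R(q)=R$. By (A1), the endomorphisms of $A_0\times S$ are locally constant on any $\overline\F_q$-scheme $S$. So the sheaf of $O$-linear $q$-quasi-isogenies from $A_0\times S$ to itself is the constant group $R^\times$.

\subsection{Families}

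\begin{prop}\label{prop:local}
Let $S$ be an $\overline\F_q$-scheme, and let $A/S$ be an abelian scheme of relative dimension $2$ with an action of $O$ and supersingular geometric fibers. Then, \'etale locally on $S$, there is an $O$-linear $q$-quasi-isogeny $A_0\times S\to A$.
\end{prop}

\begin{proof}
(1) \emph{Reduction to a henselian base.} We may assume that $S$ is affine. Then $A$, with its action, comes from an affine scheme $S_0$ of finite type over $\overline\F_q$. The ideal of the supersingular locus of $S_0$ is finitely generated and maps to the nilradical of $S$. So a power of it maps to zero, and we may assume that $S$ is of finite type. It is enough to work near a closed point $s$. By a limit argument we may replace $S$ by its henselization at $s$, which is a noetherian strictly henselian local scheme.

Let $H=\underline{\Hom}(A_0\times S,A)$. It is separated and unramified over $S$. So for $f\in H(s)$, the connected component of $H$ containing $f$ maps isomorphically onto a closed subscheme $S_f\subset S$. Fix an $O$-linear $q$-quasi-isogeny $\rho_s:A_0\to A_s$, using Lemma \ref{lem:points}.

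(2) \emph{For $a$ large and $f=q^a\rho_s$, the subscheme $S_f$ contains every generic point $\eta$ of $S$.} This is clear if $\eta=s$. Otherwise choose a discrete valuation ring $V$ and a map $\Spec V\to S$ sending the generic point to $\eta$ and the closed point to $s$. After replacing $V$ by a discrete valuation ring dominating it in a finite extension of its fraction field, Lemma \ref{lem:points} gives an $O$-linear $q$-quasi-isogeny on the generic fiber. By the N\'eron property it extends to a $q$-quasi-isogeny $\rho_V:A_{0,V}\to A_V$.

On the closed fiber, $\rho_V$ and $\rho_s$ differ by an element of $R^\times$. Composing $\rho_V$ with this element, we may assume that they agree there. For $a$ large, $q^a\rho_V$ is a $V$-point of $H$ that specializes to $f$. So $\Spec V\to S$ factors through $S_f$, and $\eta\in S_f$. There are finitely many $\eta$, so one value of $a$ works for all of them.

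(3) \emph{Conclusion.} By (2), $S_f$ is defined by a nilpotent ideal. By (A2), $q^bf$ extends to a homomorphism $g:A_0\times S\to A$ for some $b$. It is $O$-linear, because this holds at $s$ and $H$ is separated and unramified. It is an isogeny of $q$-power degree, because this holds at the closed point of the local scheme $S$.
\end{proof}

\subsection{Uniformization}

\begin{theorem}\label{thm:unif}
There is an isomorphism of stacks $[X_q/\Gamma^\pm(q)]\simeq\cM_q$. The $q$-divisible group of the universal abelian scheme over $X_q$ is the universal $q$-divisible group.
\end{theorem}

\begin{proof}
Let $\cN'(S)$ be the set of isomorphism classes of pairs $(A,\rho)$, with $A\in\cM_q(S)$ and $\rho:A_0\times\overline S\to A_{\overline S}$ an $O$-linear $q$-quasi-isogeny. Passing to $q$-divisible groups gives a map $\cN'\to\cN$, and this map is an isomorphism. Indeed, given $(X,\rho)\in\cN(S)$ with $S$ affine, choose $n$ such that $q^n\rho$ is an isogeny. The quotient of $A_0\times\overline S$ by its kernel has $q$-divisible group $X_{\overline S}$, and by (A2) it lifts uniquely to an abelian scheme over $S$ with $q$-divisible group $X$. This construction is inverse to the map above.

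Forgetting $\rho$ now gives a morphism $\cN\to\cM_q$. The schemes $S$ and $\overline S$ have the same \'etale site. So by Proposition \ref{prop:local} this morphism has sections \'etale locally, and any two choices of $\rho$ differ by a unique section of the constant group $R^\times$. Hence $\cN\to\cM_q$ is an $R^\times$-torsor, and $\cM_q=[\cN/R^\times]$.

Since $R^\times$ contains an element of norm $q$, Theorem \ref{thm:Dr} shows that it permutes transitively the open and closed subspaces of $\cN$ on which the height is constant. The stabilizer of $X_q$ consists of the $\gamma\in R^\times$ with $v_q(\Nrd\gamma)=0$. As $\Nrd\gamma\in\pm q^\Z$, this is $\Gamma^\pm(q)$.
\end{proof}

\begin{rem}
The archimedean analogue is classical. A complex torus of dimension $2$ with an action of $O$ is given by a left ideal of $O$ and a square root of $-1$ in $B\otimes\R$. These square roots form a twistor sphere. The $B$-linear endomorphisms of such a torus lie in the definite algebra $B^{\rm op}$, so real multiplication does not occur at the infinite place.
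\end{rem}

\section{Geometric properties}

We write $\cA\to\Omega$ for the generic fiber of the universal abelian scheme over $X_p$. It is a smooth proper family of abeloid surfaces, equivariant under $\Gamma^\pm(p)$.

\subsection{Real multiplication}

For $\tau\in\Omega(C)$, let $A_\tau$ be the fiber of $\cA$ at $\tau$, and put
$$E_\tau=\{g\in M_2(\Q_p):g\text{ preserves the line }\tau\subset C^2\},\qquad F_\tau=B(p)\cap E_\tau.$$
The line $\tau$ is not defined over $\Q_p$, so $E_\tau$ acts faithfully on it. Hence $E_\tau$ is a field of degree at most $2$ over $\Q_p$, and $F_\tau$ is $\Q$ or a quadratic field.

\begin{theorem}\label{thm:RM}
(i) The assignment $\tau\mapsto A_\tau$ is an equivalence from $[\Omega(C)/\Gamma^\pm(p)]$ to the groupoid of abeloid surfaces over $C$ with an action of $O$.

(ii) $\End_O(A_\tau)\otimes\Q=F_\tau$.

(iii) $A_\tau$ is algebraic if and only if $F_\tau$ is imaginary quadratic.
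\end{theorem}

\begin{proof}
(i) Let $A=G/M$ be an abeloid surface with an action of $O$, written as in (A4). Then $M\otimes\Q$ is a $B$-module of dimension at most $2$, so $M=0$. Hence $A$ is the generic fiber of a formal abelian scheme over $\cO_C$, and homomorphisms extend to these models. The action on the model is special, because ${\rm Lie}\,A$ is a module of dimension $2$ over $B\otimes C=M_2(C)$, hence the standard one. So the groupoid in question is $\varprojlim_n\cM_p(\cO_C/p^n)$. The rings $\cO_C/p^n$ are strictly henselian and $X_p(\cO_C)=\Omega(C)$, so Theorem \ref{thm:unif} gives (i).

(ii) Let $X_\tau$ be the $p$-divisible group over $\cO_C$ attached to $\tau$. Reduction modulo $p$ and $\rho$ embed $\End_O(A_\tau)$ in $B(p)$ and $\End_{O_p}(X_\tau)$ in $M_2(\Q_p)$. By (A2),
$$\End_O(A_\tau)\otimes\Q=B(p)\cap(\End_{O_p}(X_\tau)\otimes\Q).$$
The ring $\End_{O_p}(X_\tau)$ is a finite $\Z_p$-algebra, so its units span it over $\Q_p$. These units are the elements of $\GL_2(\Q_p)$ with unit determinant that fix the point $\tau$ of $X_p$. By Theorem \ref{thm:Dr} they form the group $\cO_{E_\tau}^\times$, which spans $E_\tau$.

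(iii) Suppose that $F_\tau$ is imaginary quadratic. The prime $p$ does not split in it, since $F_\tau\otimes\Q_p\subset E_\tau$. The other primes dividing $\Delta$ do not split either, since $F_\tau\subset B(p)$. So $B\otimes F_\tau\simeq M_2(F_\tau)$, and $\End(A_\tau)\otimes\Q$ contains a nontrivial idempotent $e$. Choose $n\geq1$ with $ne$ integral. The identity components of $\ker(ne)$ and $\ker(n-ne)$ are abeloid of dimension one, that is, elliptic curves. The map $(n-ne,ne)$ from $A_\tau$ to their product is finite, so $A_\tau$ is projective.

Conversely, suppose that $A_\tau$ is algebraic. By the Lefschetz principle we may regard it as a complex abelian surface. Identify $H_1(A_\tau,\Q)$ with the left $B$-module $B$. The complex structure is right multiplication by some $j\in B\otimes\R$ with $j^2=-1$. Average a Riemann form over the compact group $(B\otimes\R)^1$. The result $\psi$ is still positive. It is still rational, because the projection onto the invariants of the reductive group $B^1$ is defined over $\Q$. Being invariant and alternating, it has the form
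$$\psi(x,y)=\Trd(xu\bar y),\qquad u\in B^\times,\quad\bar u=-u.$$
The relation $\psi(xj,yj)=\psi(x,y)$ says that $u$ commutes with $j$. So right multiplication by $u$ lies in $\End_O(A_\tau)\otimes\Q$, and $u^2=-\Nrd u<0$.
\end{proof}

\begin{rem}
The group $\Gamma(p)$ is dense in $\SL_2(\Q_p)$. A torsion-free cocompact lattice in $\SL_2(\Q_p)$ is free, and it remains such a lattice when its generators are moved slightly. So it can be approximated by lattices $\Lambda\subset\Gamma(p)$. For these, $\cA/\Lambda\to\Omega/\Lambda$ is a smooth proper family of abeloid surfaces over a projective Mumford curve, with only countably many algebraic fibers.
\end{rem}

\subsection{Intersection numbers}

Let $q\nmid\Delta$. Then $O'=\End_O(A_0)$ is a maximal order in the division algebra $B(q)$ of discriminant $q\Delta$, by (A3). Its group of norm one elements is $\Gamma=\Gamma(q)$, which acts properly discontinuously and cocompactly on the complex upper half plane $\mathbb H$.

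Let $\fo$ be a real quadratic order and $\alpha:\fo\to O'$ an optimal embedding. Let $Z(\alpha)\subset X_q$ be the closed formal subscheme over which $\alpha(\fo)$ lifts to endomorphisms of the universal abelian scheme. Let $\Gamma_\alpha$ be the image under $\alpha$ of the units of norm one. The \emph{real multiplication cycle} of $\alpha$ is
$$\cZ(\alpha)=[Z(\alpha)/\Gamma_\alpha]\longrightarrow[X_q/\Gamma].$$
Let $g(\alpha)\subset\mathbb H$ be the axis of $\Gamma_\alpha$, oriented by the fundamental unit of norm one.

Let $\alpha_1,\alpha_2$ be optimal embeddings of orders $\fo_1,\fo_2$ with coprime discriminants. The fiber product of the two cycles is
$$\coprod_{\gamma\in\Gamma_{\alpha_1}\backslash\Gamma/\Gamma_{\alpha_2}}\big[(Z(\alpha_1)\cap\gamma Z(\alpha_2))/\{\pm1\}\big].$$
It has infinitely many components, because the cycles have to be intersected in the direction of the classifying space as well. Since $\mathbb H$ is contractible, we represent $[X_q/\Gamma]$ by $(X_q\times\mathbb H)/\Gamma$, and $\cZ(\alpha)$ by $(Z(\alpha)\times g(\alpha))/\Gamma_\alpha$. The intersection number is then defined as
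\begin{equation}\label{eq:int}
(\cZ(\alpha_1)\cdot\cZ(\alpha_2))_q=\sum_{\gamma\in\Gamma_{\alpha_1}\backslash\Gamma/\Gamma_{\alpha_2}}\big(g(\alpha_1)\cdot\gamma g(\alpha_2)\big)\,\length\big(Z(\alpha_1)\cap\gamma Z(\alpha_2)\big).
\end{equation}
The first factor is the signed intersection number of two geodesics. It vanishes for almost all $\gamma$, since two distinct closed geodesics on $\Gamma\backslash\mathbb H$ meet in finitely many points.

Let $[\alpha_1\cdot\alpha_2]_q$ be the largest $n\geq1$ such that $\alpha_1(\fo_1)$ and $\alpha_2(\fo_2)$ have the same image in $O'/q^{n-1}O'$. The right-hand side below is the $q$-weighted intersection number of \cite[\S3]{DV1}.

\begin{theorem}\label{thm:int}
We have
$$(\cZ(\alpha_1)\cdot\cZ(\alpha_2))_q=\sum_{\gamma\in\Gamma_{\alpha_1}\backslash\Gamma/\Gamma_{\alpha_2}}\big(g(\alpha_1)\cdot\gamma g(\alpha_2)\big)\,[\alpha_1\cdot\gamma\alpha_2\gamma^{-1}]_q .$$
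\end{theorem}

\begin{proof}
Since $\gamma Z(\alpha_2)=Z(\gamma\alpha_2\gamma^{-1})$, it suffices to show that $Z(\alpha_1)\cap Z(\alpha_2)$ has length $[\alpha_1\cdot\alpha_2]_q$. By symmetry we may assume that the discriminant of $\fo_1$ is prime to $q$. The prime $q$ does not split in $\fo_1$, since $B(q)_q$ is a division algebra. So $\fo_1\otimes\Z_q\simeq\Z_{q^2}$.

By (A2) and Theorem \ref{thm:Gross}, $Z(\alpha_1)=\Spf W$, and $Z(\alpha_2)$ contains its subscheme $\Spec W/q^n$ if and only if
$$\alpha_2(\fo_2)\subset\alpha_1(\fo_1\otimes\Z_q)+q^{n-1}O'_q.$$
This fails for large $n$, because the two quadratic fields are different. Both embeddings are optimal, so both orders have images of cardinality $q^{2(n-1)}$ in $O'/q^{n-1}O'$. Hence the inclusion holds if and only if the two images are equal.
\end{proof}

\subsection{The primitive comparison theorem}\label{sec:prim}

Let $\Gamma\to\SL_2(\Q_p)$ be a homomorphism, and let $f:Y\to\Omega$ be smooth, proper and $\Gamma$-equivariant. In this subsection we assume that $\Gamma$ itself has finitely many orbits on the Bruhat-Tits tree $\mathcal T$, and that the stabilizer $\Gamma_\sigma$ of each vertex or edge $\sigma$ has a finite classifying complex.

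Fix a rational number $r$ with $1/2<r<1$. For a vertex $v$, let $U_v(r)\subset\Omega$ be the affinoid lying over the closed ball of radius $r$ around $v$ in $\mathcal T$. It is the complement of $p+1$ open discs in $\mathbb P^1$. For an edge $e=\{v,w\}$, let $U_e(r)$ be the closed annulus $U_v(r)\cap U_w(r)$. The $U_v(r)$ cover $\Omega$, and the $U_e(r)$ are the only nonempty intersections. Put $Y_\sigma(r)=f^{-1}(U_\sigma(r))$. This space is quasi-compact and stable under $\Gamma_\sigma$.

Orient each edge from its even to its odd vertex. This orientation is preserved by $\SL_2(\Q_p)$. For a contravariant functor $\cH$ from quasi-compact rigid varieties to complexes, define
\begin{equation}\label{eq:Hr}
\cH^{(r)}=\Big[\bigoplus_{v\bmod\Gamma}\cH(Y_v(r))^{h\Gamma_v}\to\bigoplus_{e\bmod\Gamma}\cH(Y_e(r))^{h\Gamma_e}\Big].
\end{equation}

\begin{lem}\label{lem:finite}
(i) The complex $\cH^{(r)}$ has a finite filtration, natural in $\cH$ and $r$, whose graded pieces are shifts of complexes $\cH(Y_\sigma(r))$. In particular $\cH\mapsto\cH^{(r)}$ commutes with limits, colimits and tensor products with a fixed complex.

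(ii) If $\cH$ is a sheaf for the analytic topology, then $\cH^{(r)}\simeq\cH(Y)^{h\Gamma}=\cH([Y/\Gamma])$, compatibly with the change of $r$.
\end{lem}

\begin{proof}
For (i), filter the classifying complexes of the $\Gamma_\sigma$ by their cells. For (ii), the \v{C}ech complex of the covering gives
$$\cH(Y)=\Big[\prod_v\cH(Y_v(r))\to\prod_e\cH(Y_e(r))\Big].$$
Now take homotopy fixed points and apply Shapiro's lemma.
\end{proof}

Call a map of complexes of almost $\cO_C$-modules \emph{small} if it has almost finitely generated image on each cohomology group.

\begin{lem}\label{lem:small}
Let $M_0\to M_1\to\cdots\to M_n$ be maps of filtered complexes, each with $n$ graded pieces. If every map is small on every graded piece, then $M_0\to M_n$ is small.
\end{lem}

\begin{proof}
We use induction on $n$. Let $M'_j$ be the first step of the filtration of $M_j$, and let $M''_j$ be the quotient. Let $I$ be the image of $H^i(M_0)$ in $H^i(M_{n-1})$, and let $I'$ be the kernel of $I\to H^i(M''_{n-1})$. By induction, $I/I'$ is almost finitely generated. The module $I'$ comes from $H^i(M'_{n-1})$, so its image in $H^i(M_n)$ is almost finitely generated. Hence so is the image of $I$.
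\end{proof}

\begin{prop}\label{prop:prim}
The complex $\rg_{\et}([Y/\Gamma]_C,\Z_p)$ is perfect, and the natural map
$$\rg_{\et}([Y/\Gamma]_C,\Z_p)\otimes_{\Z_p}\BdR^+\to\rg_{\proet}([Y/\Gamma]_C,\mathbb B_{\dR}^+)$$
is an isomorphism.
\end{prop}

\begin{proof}
All spaces in this proof are over $C$.

(1) \emph{The groups $H^i([Y/\Gamma],\cO^+/p)$ are almost finitely generated.} Take $\cH=\rg(-,\cO^+/p)$. By Theorem \ref{thm:Sch}(ii), we can refine the filtration of $\cH^{(r)}$ so that its graded pieces are almost isomorphic to shifts of
$$\rg(U_\sigma(r),R^jf_*\F_p\otimes\cO^+/p).$$
In a suitable coordinate, $U_\sigma(r)$ is a rational subset of the torus. For $r'<r$, the rational subset $U_\sigma(r')$ is relatively compact in $U_\sigma(r)$. So Theorem \ref{thm:Sch}(i) shows that $\cH^{(r)}\to\cH^{(r')}$ is small on graded pieces. Let $n$ be the number of graded pieces, and choose $r_0>\cdots>r_n$ in $(1/2,1)$. By Lemma \ref{lem:small} the map $\cH^{(r_0)}\to\cH^{(r_n)}$ is small. By Lemma \ref{lem:finite}(ii) it is an isomorphism. This proves (1).

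(2) \emph{Each $H^i([Y/\Gamma],\F_p)$ is finite, and
$$H^i([Y/\Gamma],\F_p)\otimes\cO_C/p\to H^i([Y/\Gamma],\cO^+/p)$$
is an almost isomorphism.} This follows from (1) as at the end of the proof of \cite[Theorem 5.1]{Sch}. We recall the argument. Choose $\pi\in\cO_{C^\flat}$ with $|\pi^\sharp|=|p|$. The modules $M_m=H^i([Y/\Gamma],\widehat\cO^{\flat+}/\pi^m)$ have transition maps and Frobenius isomorphisms, and $M_1$ is almost finitely generated. By \cite[Lemma 2.12]{Sch} they are almost isomorphic to $(\cO_{C^\flat}/\pi^m)^d$ for some $d$, compatibly with these structures. We pass to the limit over $m$ and invert $\pi$, which is allowed by Lemma \ref{lem:finite} and the quasi-compactness of the $Y_\sigma(r)$. This gives $H^i([Y/\Gamma],\widehat\cO^\flat)=(C^\flat)^d$ with its usual Frobenius. The Artin-Schreier sequence then gives $H^i([Y/\Gamma],\F_p)=\F_p^d$, and (2) follows.

(3) The complex $\rg_{\et}([Y/\Gamma],\Z_p)$ is derived $p$-complete, and it is bounded by Lemma \ref{lem:finite}(i). So it is perfect by (2). The complexes in (2) are discrete as condensed complexes, again by Lemma \ref{lem:finite}(i), so the following limits and colimits may be taken in solid modules. Completing (2) at $p$ and inverting $p$ gives
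$$\rg_{\et}([Y/\Gamma],\Z_p)\otimes_{\Z_p}C\simeq\rg_{\proet}([Y/\Gamma],\widehat\cO).$$
This is the map of the proposition modulo $t$. Both sides of that map are derived $t$-complete, so it is an isomorphism.
\end{proof}

\section{Applications}

\subsection{The semistable conjecture}

\begin{theorem}\label{thm:cst}
Let $\Gamma$ be of finite type, and let $Y\to\Omega$ be smooth, proper and $\Gamma$-equivariant. Put
$$V=H^i_{\et}([Y/\Gamma]_C,\Z_p)[1/p],\qquad D=H^i_{\HK}([Y/\Gamma]_C).$$

(1) The spaces $V$, $D$, $H^i_{\dR}([Y/\Gamma])$ and $\bigoplus_{a+b=i}H^a([Y/\Gamma],\Omega^b_Y)$ have the same finite dimension. In particular the Hodge-de Rham spectral sequence degenerates at $E_1$.

(2) There is an isomorphism $V\otimes_{\Q_p}\Bst\simeq D\otimes_K\Bst$, functorial in $Y$ and compatible with $\varphi$, $N$ and $\mathscr G_K$. It induces a filtered isomorphism
$$V\otimes_{\Q_p}\BdR\simeq H^i_{\dR}([Y/\Gamma])\otimes_K\BdR.$$
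\end{theorem}

\begin{proof}
All these groups are $\Q$-vector spaces, so those of $\Gamma$ are the invariants in those of a normal subgroup of finite index. We may therefore assume that $\Gamma$ is as in Section \ref{sec:prim}. By Lemma \ref{lem:finite}, applying \eqref{eq:Hr} to the functors in Theorem \ref{thm:Bos} shows that its three statements hold for $[Y/\Gamma]$.

(1) Proposition \ref{prop:prim} and Theorem \ref{thm:Bos}(ii) give a filtered isomorphism
\begin{equation}\label{eq:dR}
\rg_{\et}([Y/\Gamma]_C,\Z_p)\otimes_{\Z_p}\BdR\simeq\rg_{\dR}([Y/\Gamma])\otimes_K\BdR.
\end{equation}
Since $C$ is a flat solid $K$-module, its graded piece of degree zero gives
$$V\otimes_{\Q_p}C\simeq\bigoplus_{a+b=i}H^a([Y/\Gamma],\Omega_Y^b)\otimes_KC(-b).$$
A solid $K$-module $M$ for which $M\otimes_KC$ is finite free over $C$ is finite dimensional. Indeed, $K$ is a direct summand of $C$, so $M$ is a direct summand of the Banach space $M\otimes_KC$. It is therefore a Banach space, and it has finite rank. So the Hodge cohomology is finite dimensional, of total dimension $\dim V$ in degree $i$. Then $\rg_{\dR}([Y/\Gamma])$ is perfect, and \eqref{eq:dR} shows that $\dim H^i_{\dR}=\dim V$. This gives the degeneration. Finally $\dim D=\dim H^i_{\dR}$, by Theorem \ref{thm:Bos}(i) and the same remark on solid modules.

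(2) By the degeneration, \eqref{eq:dR} induces a filtered isomorphism on $H^i$. By Theorem \ref{thm:Bos}(iii) and \eqref{eq:Blog}, its restriction to $V$ factors as
$$V\to(D\otimes_K\Bst)^{N=0,\varphi=1}\to H^i_{\dR}([Y/\Gamma])\otimes_K\BdR.$$
Let $\alpha:V\otimes\Bst\to D\otimes\Bst$ be the linear extension of the first map. It commutes with $\varphi$, $N$ and $\mathscr G_K$. Let $\delta\in\Bst$ be its determinant in bases of $V$ and $D$. The base change of $\alpha$ to $\BdR$ is injective, because the isomorphism above factors through it. So $\delta\neq0$. The group $\mathscr G_K$ acts linearly on $\det V$ and $\det D$, so the line $K\delta$ is $\mathscr G_K$-stable. Hence $\delta\in K^\times t^n$ for some $n$. This is a unit of $\Bst$, so $\alpha$ is an isomorphism.
\end{proof}

\subsection{Kuga-Sato families and newforms}

Let $\Gamma=\Gamma(p)$. By strong approximation it is dense in $\SL_2(\Q_p)$. So it has one orbit of edges and two orbits of vertices on $\mathcal T$. The stabilizers $\Gamma_v$, $\Gamma_w$ of two adjacent vertices are the norm one groups of maximal orders in $B(p)$. Their intersection $\Gamma_e$ is the norm one group of an Eichler order of level $p$. These three groups are lattices in $\SL_2(\R)$. In a torsion-free congruence subgroup of $\Gamma$, the stabilizers are therefore fundamental groups of compact surfaces, possibly with boundary. So $\Gamma$ is of finite type.

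\subsubsection{The coefficients}

Let $k\geq2$ be even, and let $f:Y=\cA^k\to\Omega$ be the $k$-th fiber power. The multiplicative monoid $\Sigma=M_k(O)$ acts on $Y$ over $\Omega$, and it commutes with $\Gamma$.

The isocrystal $H^1_{\rm cris}(A_0)[1/p]$ is isoclinic of slope $1/2$. Under the commuting actions of $B\otimes K$ and $B(p)\otimes K$, which are matrix algebras, it is $K^2\otimes K^2$. By Cauchy's formula,
$$H^*_{\rm cris}(A_0^k)[1/p]=\textstyle\bigwedge^*(K^{2k}\otimes K^2)=\bigoplus_\lambda S_\lambda(K^{2k})\otimes S_{\lambda'}(K^2).$$
One of these summands is $\bigwedge^k(K^{2k})\otimes P$, in degree $k$, where $P=\Sym^k(K^2)$.

The monoid $\Sigma$ is Zariski dense in $M_k(B)$. So the image of $\Q_p[\Sigma]$ in the endomorphisms of this sum is a product of central simple $\Q_p$-algebras, one for each $\lambda$. The factor for $\bigwedge^k$ has the Brauer class of $B_p^{\otimes k}$, which is trivial since $k$ is even. Choose $\varepsilon\in\Q_p[\Sigma]$ mapping to an idempotent of rank one in this factor and to zero in the others. Its image on $H^*_{\rm cris}(A_0^k)[1/p]$ is $P$, in degree $k$, with Frobenius of slope $k/2$.

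The \'etale cohomology of a fiber of $f$ is a form of the same representation of $M_k(B)$. So $\varepsilon$ is also an idempotent on $\bigoplus_jR^jf_*\Q_p$, and its image is a local system $\mathbb L_k\subset R^kf_*\Q_p$ of rank $k+1$. The Leray spectral sequence gives
$$H^i_{\et}([\Omega/\Gamma]_C,\mathbb L_k)=H^{i+k}_{\et}([Y/\Gamma]_C,\Q_p)[1/\varepsilon].$$
On finite dimensional spaces, inverting $\varepsilon$ picks out a functorial direct summand. So Theorem \ref{thm:cst} applies to these groups.

\subsubsection{The cohomology}

For even $n$, let $\cO(n)$ be the space of global sections of $(\Omega^1_\Omega)^{\otimes n/2}$. These are the rigid analytic functions on $\Omega$ with the action of weight $n$. Let $s=\dim S_{k+2}(\Gamma_0(\Delta))^{\rm new}$.

\begin{theorem}\label{thm:KS}
(1) $H^i_{\et}([\Omega/\Gamma]_C,\mathbb L_k)=0$ for $i\neq2$.

(2) The representation $V=H^2_{\et}([\Omega/\Gamma]_C,\mathbb L_k)$ is semistable. One has $D_{\rm st}(V)=D_0\oplus D_1$, where $D_j$ is isoclinic of slope $k/2+j$ and of dimension $2s$. The map $N:D_1\to D_0$ is an isomorphism.

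(3) The Hodge filtration of $D_{\dR}(V)$ has two graded pieces,
$${\rm gr}^0=H^2(\Gamma,\cO(-k)),\qquad{\rm gr}^{k+1}=H^1(\Gamma,\cO(k+2)).$$
Both have dimension $2s$. All other cohomology groups of $\Gamma$ with values in $\cO(-k)$ or $\cO(k+2)$ vanish.
\end{theorem}

\begin{proof}
(a) \emph{Group cohomology.} Since $k>0$, the groups $\Gamma_v$, $\Gamma_w$ and $\Gamma_e$ have cohomology with values in $P$ only in degree $1$. Put
$$M_0=H^1(\Gamma_v,P)\oplus H^1(\Gamma_w,P),\qquad M_1=H^1(\Gamma_e,P).$$
Restriction and corestriction give maps $\res:M_0\to M_1$ and $\cores:M_1\to M_0$. An element of norm $p$ that normalizes the Eichler order identifies the two summands of $M_0$. Up to the signs of rows and columns,
$$\cores\circ\res=\begin{pmatrix}p+1&p^{-k/2}T_p\\p^{-k/2}T_p&p+1\end{pmatrix}.$$
By the Eichler-Shimura isomorphism and the Jacquet-Langlands correspondence, an eigenvalue of $T_p$ either belongs to a cusp form of weight $k+2$ and level $\Delta/p$, or equals $1+p^{k+1}$. In the first case the eigenvalue of $p^{-k/2}T_p$ has absolute value at most $2\sqrt p<p+1$. In the second case it is larger than $p+1$. So $\cores\circ\res$ is invertible. Hence $\res$ is injective, $\cores$ is surjective, and
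\begin{equation}\label{eq:new}
\ker(\cores)\to\coker(\res)\quad\text{is an isomorphism.}
\end{equation}
By the same two theorems these spaces have dimension $\dim M_1-\dim M_0=2s$. Eisenstein classes occur only when $\Delta=p$, and then they contribute $2$ to both dimensions.

(b) \emph{Hyodo-Kato cohomology.} Put $D^i=H^{i+k}_{\HK}([Y/\Gamma]_C)[1/\varepsilon]$. The space $Y$ has a $\Gamma$-equivariant semistable model over $\cO_K$, which is an abelian scheme over $X_p$. So its Hyodo-Kato cohomology is the rational log-crystalline cohomology of the special fiber, with trivial action of $\mathscr G_K$. The universal quasi-isogeny $\rho$ identifies the relative crystalline cohomology of this abelian scheme with the constant $F$-isocrystal $H^*_{\rm cris}(A_0^k)[1/p]$, equivariantly for $\Gamma$ and $\Sigma$. The Leray spectral sequence therefore gives
$$D^i=H^i(\Gamma,P\otimes_K\rg_{\HK}(\Omega_C)).$$

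The special fiber of $X_p$ is a union of projective lines with dual graph $\mathcal T$. We compute $\rg_{\HK}(\Omega_C)$ with the Steenbrink complex of \cite{Mok,Nak}. This complex is $\Gamma$-equivariant, because $\Gamma$ preserves the orientation of the edges. Its weight filtration has the three graded pieces
$$\prod_{\rm edges}K[-1],\qquad\prod_{\rm vertices}\big(K\oplus K(-1)[-2]\big),\qquad\prod_{\rm edges}K(-1)[-1].$$
The boundary maps are the restriction and Gysin maps. Up to sign, $N$ is induced by the identity from the third piece to the first. Tensor with $P$ and take the cohomology of $\Gamma$. By Shapiro's lemma, the $E_1$-page consists of the two complexes
$$M_0\xrightarrow{\res}M_1\quad\text{in degrees }1,2,\qquad M_1(-1)\xrightarrow{\cores}M_0(-1)\quad\text{in degrees }2,3.$$
By (a), $D^i=0$ for $i\neq2$, and there is an exact sequence
$$0\to\coker(\res)\to D^2\to\ker(\cores)(-1)\to0.$$
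The outer terms have dimension $2s$ and slopes $k/2$ and $k/2+1$. The operator $N$ induces the map \eqref{eq:new}, up to sign. Together with Theorem \ref{thm:cst}, this proves (1) and (2).

(c) \emph{The Hodge filtration.} The Gauss-Manin connection of $\cA/\Omega$ is $(K^2\otimes K^2)\otimes\cO_\Omega$. Its Hodge filtration is stable under $B$, so it is $K^2\otimes\omega$ for a line bundle $\omega\subset K^2\otimes\cO_\Omega$. The period map is \'etale \cite[Chapter 5]{RZ}, so the Kodaira-Spencer map gives $\omega^2\simeq\Omega^1_\Omega$.

After inverting $\varepsilon$ and shifting by $k$, the Hodge cohomology of $Y$ is thus computed by the graded pieces of the filtered complex $P\otimes\cO_\Omega\to P\otimes\Omega^1_\Omega$. In degrees $1,\dots,k$ the graded differential is an isomorphism. The remaining pieces are $\omega^{-k}$ in degree $0$ and $\omega^{k+2}[-1]$ in degree $k+1$. As $\Omega$ is Stein, their equivariant cohomology groups are $H^i(\Gamma,\cO(-k))$ and $H^{i-1}(\Gamma,\cO(k+2))$. By Theorem \ref{thm:cst}(1), these are the graded pieces of the de Rham cohomology. In particular they vanish for $i\neq2$.

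Let $h=\dim{\rm gr}^{k+1}$. Since $V$ is semistable, its Hodge and Newton polygons have the same endpoint:
$$(k+1)h=2s\cdot\tfrac k2+2s\big(\tfrac k2+1\big).$$
So $h=2s$, and $\dim{\rm gr}^0=4s-h=2s$.
\end{proof}

\end{document}
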